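\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage{fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}{\noindent{\bf Proof} }{\hfill\rule{6pt}{6pt}\par\medskip}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\operatorname{\mathbb{P}}}
\newcommand{\E}{\operatorname{\mathbb{E}}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\trace}{\operatorname{Tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\eps}{\epsilon}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{Sharp Bounds for Recovering Sparse Vectors from\\ Fourier Samples of Any Length}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine, to first order, how many random Fourier coefficients $\ell_1$ minimization needs in order to recover an arbitrary fixed $s$-sparse vector in $\C^N$. The result holds for every length $N$ and for $1\ll s\le N^{1-c}$. The answer is $\max\{s\log(N/s),\,D\log D\}$, where $N/D$ is the smallest size of the Fourier support of a nonzero $s$-sparse vector. (Near the jumps of $D$, the sparsity must be allowed to vary by a factor $1+\eps$.) Thus for prime $N$ the worst signal needs no more Fourier samples than it would Gaussian measurements, while for $N$ a power of two the threshold depends on the position of $s$ between consecutive powers of two. The proof rests on two results of independent interest. One is a small-ball criterion for the least eigenvalue of a sample covariance matrix, with the sharp constant at the coupon collector scale. The other shows that a vector which is nearly sparse in time and frequency, within a bounded factor of the uncertainty limit, can only exist if an exactly sparse one does.
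\end{abstract}

{\bf Keywords.} $\ell_1$-norm minimization, partial Fourier matrices, duality, uncertainty principles, random matrices.

\section{Introduction}

Compressed sensing began with a theorem about Fourier samples. Cand\`es, Romberg and Tao~\cite{CRT06} showed that any fixed vector in $\C^N$ with at most $s$ nonzero entries is recovered by $\ell_1$ minimization from $Cs\log N$ randomly chosen Fourier coefficients, with $C$ about $20$. For Gaussian measurements the corresponding count is now well understood. Cand\`es and Recht~\cite{CR13} gave a short duality proof that about $2s\log N$ real measurements suffice, and the threshold is $(2+o(1))s\log(N/s)$ when $1\ll s\ll N$~\cite{DT09,CRPW12,ALMT14}. For complex signals this amounts to $(1+o(1))s\log(N/s)$ complex measurements.

The minimum number of Fourier coefficients is singled out in~\cite{CR13} as a much harder question. Fourier samples have no rotation invariance, so the count depends on the signal. It also depends on the arithmetic of $N$. When $s$ divides $N$, a vector supported on the subgroup of order $s$ (a Dirac comb) can have its whole Fourier transform in one residue class modulo $s$, and hitting every class takes $s\log s$ samples. For other pairs $(N,s)$ one has to understand all the ways in which a vector might come close to being a comb.

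In this paper we find the minimum number for every $N$. It is the larger of two quantities: the Gaussian threshold, and a coupon collector threshold that is read off from the exact uncertainty principle in $\Z_N$.

The earlier guarantees for an arbitrary fixed signal have the form $Cs\log N$ with a constant far from sharp~\cite{CRT06,CP11}, and they do not distinguish between lengths. Donoho and Tanner~\cite{DT09b} observed numerically that random signals behave alike under Fourier and Gaussian measurements. Chen et al.~\cite{Chen26a} recently proved this for uniformly random supports and phases when $s$ is proportional to $N$; see also~\cite{Chen26b}. Their theorems do not apply to a prescribed support. Restricted isometry bounds cover all supports at once, but cost at least one more logarithm~\cite{HR17,BIK26}. The obstruction caused by combs appears in~\cite{DS89,CRT06,BLM18}.

To state the results, let $\hat x(\omega)=\sum_{t\in\Z_N}x(t)e^{-2\pi i\omega t/N}$, and let $\Omega$ be a uniformly random subset of $\Z_N$ with $m$ elements. We say that $x_0\in\C^N$ is \emph{recovered} if it is the unique solution of
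\begin{equation}\label{eq:bp}
\begin{array}{ll}\mbox{minimize}&\|x\|_1\\ \mbox{subject to}&\hat x(\omega)=\hat x_0(\omega),\quad\omega\in\Omega.\end{array}
\end{equation}
Logarithms are natural. Define
\[
D(N,s)=\max\Bigl\{\frac{N}{|\supp\hat f|}\,:\,0<|\supp f|\le s\Bigr\},\qquad
M(N,s)=\max\bigl\{s\log(N/s),\ D(N,s)\log D(N,s)\bigr\}.
\]

\begin{theorem}\label{thm:main}
For all $\eps,c\in(0,1)$ there is $s_0$ such that the following statements hold whenever $s_0\le s\le N^{1-c}$.
\begin{itemize}
\item If $m\ge(1+\eps)M(N,(1+\eps)s)$, then each $s$-sparse vector is recovered with probability at least $1-\eps$.
\item If $m\le(1-\eps)M(N,s)$, then some $s$-sparse vector is recovered with probability at most $\eps$.
\end{itemize}
\end{theorem}

The function $D$ is classical. One always has $D\le s$~\cite{DS89}, with equality when $s$ divides $N$. For prime $N$ one has $D=N/(N-s+1)$~\cite{Tao05}. For $N=p^k$ and $bp^j\le s<(b+1)p^j$, where $1\le b<p$, one has $D=p^{j+1}/(p-b+1)$~\cite{DVB08}. In general $d\le D\le dd'/(d+d'-s)$, where $d\le s<d'$ are consecutive divisors of $N$~\cite{Mes06}. Let $m_*(N,s)$ be the least $m$ for which each $s$-sparse vector is recovered with probability at least $1/2$. For $s\to\infty$ and $s\le N^{1-c}$, Theorem~\ref{thm:main} gives
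\[
m_*(N,s)\sim\begin{cases}
s\log(N/s)&\text{if $N$ is prime, or if $s\le\sqrt N$},\\
s\max\{\log(N/s),\log s\}&\text{if $s$ divides $N$},\\
s\max\{\log(N/s),\alpha^{-1}\log s\}&\text{if $N=2^k$ and $s=\lceil\alpha2^j\rceil$, with $\alpha\in[1,2)$ fixed}.
\end{cases}
\]
For instance, if $s=2^j\approx N^{0.9}$, then a length $N=2^k$ needs nine times as many samples as a neighboring prime length.

Our second result shows, for every $N$, that only supports containing a comb can be worse than Gaussian. Call a sequence of supports $T$, with $|T|=s$, \emph{comb-free} if there is no subsequence along which cosets $C$ of subgroups of $\Z_N$ satisfy $\liminf|C|/s>0$ and $|C\setminus T|=o(s)$. ``With high probability'' means with probability tending to one.

\begin{theorem}\label{thm:free}
Fix $\eps,c\in(0,1)$, and let $s\to\infty$ with $s\le N^{1-c}$. Let $x_0$ have support $T$, with $|T|=s$, and let $\sigma$ be its vector of phases, extended by zero outside $T$.
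\begin{itemize}
\item If the supports are comb-free and $m\ge(1+\eps)s\log(N/s)$, then $x_0$ is recovered with high probability.
\item If $\|\hat\sigma\|_\infty=o(s)$, $\|\hat\sigma\|_\infty\le\sqrt s\,N^{o(1)}$ and $m\le(1-\eps)s\log(N/s)$, then with high probability $x_0$ is not recovered.
\end{itemize}
\end{theorem}

When $s/\log N\to\infty$, random signs on any support satisfy the conditions on $\hat\sigma$, by Hoeffding's inequality.

Section~\ref{sec:dual} shows that a dual multiplier exists above the Gaussian threshold as soon as the columns indexed by $T$ are well conditioned. It then reduces conditioning to a deterministic small-ball condition. Section~\ref{sec:unc} proves the uncertainty principle that verifies this condition. Section~\ref{sec:bounds} combines these results and proves the lower bounds. We close with some extensions and limitations.

\section{Dual Multipliers and Small-Ball Conditions}\label{sec:dual}

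It suffices to prove our results along sequences with $s\to\infty$ and $s\le N^{1-c}$. We suppress the index of the sequence. Constants may depend on the fixed parameters, and $o_P$ and $O_P$ denote bounds in probability.

Let $\chi_\omega(t)=e^{2\pi i\omega t/N}$, and let $\E_\omega$ and $\E_t$ denote averages over $\Z_N$. Then $\hat x(\omega)=\chi_\omega^*x$, $x=\E_\omega\hat x(\omega)\chi_\omega$ and $\E_\omega|\hat x(\omega)|^2=\|x\|_2^2$.

A \emph{Bernoulli sample with parameter $m$} is the set $\{\omega:\xi_\omega=1\}$, where the $\xi_\omega\in\{0,1\}$ are independent with mean $m/N$. We will always have $m\to\infty$ and $m=o(N)$. A Bernoulli sample, and likewise the set of values of $m$ independent uniform draws, then has $(1+o_P(1))m$ elements and is uniform given its size. Recovery is monotone in $\Omega$, so we may use any of the three models. This section uses Bernoulli samples.

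Fix a set $T\supset\supp x_0$ with $|T|=s$. Let $\sigma$ vanish outside $T$, have modulus one on $T$, and equal $x_0/|x_0|$ on $\supp x_0$. Let $a_\omega\in\C^T$ be the restriction of $\chi_\omega$ to $T$, and put
\[
\lambda=\frac ms,\qquad G=\frac1m\sum_\omega\xi_\omega a_\omega a_\omega^*.
\]
Note that $\|a_\omega\|_2^2=s$ and $\E_\omega a_\omega a_\omega^*=I$. The following criterion is standard~\cite{Fuchs04,CRT06}.

\begin{lemma}\label{lem:cert}
Suppose that the $a_\omega$, $\omega\in\Omega$, span $\C^T$. Suppose also that some $y\in\operatorname{span}\{\chi_\omega:\omega\in\Omega\}$ equals $\sigma$ on $T$ and satisfies $|y(t)|<1$ for $t\notin T$. Then $x_0$ is recovered.
\end{lemma}

\begin{proof}
Let $h\neq0$ have $\hat h=0$ on $\Omega$. Then $y^*h=0$, and $h$ is not supported on $T$. Hence
\[
\|x_0+h\|_1\ge\|x_0\|_1+\Re\sigma^*h+\sum_{t\notin T}|h(t)|\ge\|x_0\|_1+\sum_{t\notin T}(1-|y(t)|)|h(t)|>\|x_0\|_1.
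\]
\end{proof}

\subsection{Constructing a Dual Multiplier}\label{sec:construct}

In this subsection we fix $\eps,\delta,\theta\in(0,1]$ and assume that
\begin{equation}\label{eq:assume}
(1+\eps)\log(N/s)\le\lambda=O(\log N),\qquad G\succeq\theta I\ \text{ with high probability.}
\end{equation}
In particular $\lambda\ge c\log N$. We start from
\[
y_0=\frac1m\sum_\omega\xi_\omega\hat\sigma(\omega)\chi_\omega,
\]
which satisfies $\E y_0=\sigma$ and $\E|y_0(t)-\sigma(t)|^2\le1/\lambda$ for each $t$. We measure errors by
\[
\rho(w)=\max\{\|w\|_2/\sqrt s,\ \|w\|_1/s\}.
\]
For $w$ supported on $T$, this equals $\|w\|_2/\sqrt s$.

\begin{lemma}\label{lem:rough}
There are a constant $\eta>0$ and a random vector $w$ with $\rho(w)=o_P(1)$ such that $y_0+w$ equals $\sigma$ on $T$ and has modulus at most $1-\eta$ elsewhere.
\end{lemma}

\begin{proof}
Choose $\eta>0$ with $(1-6\eta)(1+\eps)\ge1+\eta$. The variable $Y=\sum_\omega\xi_\omega|\hat\sigma(\omega)|^2/s^2$ has mean $\lambda$ and variance at most $\lambda$. So the event $\mathcal E=\{Y\le(1+\eta)\lambda\}$ has high probability.

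Fix $t$ and a complex number $\zeta$ of modulus one. Put $z_\omega=2\zeta\hat\sigma(\omega)\chi_\omega(t)/s$ and $F(z)=\exp(\Re z-|z|^2/4)$. By independence,
\[
\E\exp\bigl(2\lambda\Re(\zeta y_0(t))-Y\bigr)\le\exp\bigl(m(\E_\omega F(z_\omega)-1)\bigr).
\]
Expand $F(z)=e^{-|z|^2/4}\sum_{j,k\ge0}(z/2)^j(\bar z/2)^k/(j!\,k!)$. The terms with $j=k$ sum to at most one. Therefore
\[
\E_\omega F(z_\omega)-1\le b(t):=\sum_{j\ne k}\frac{|\E_\omega\phi_{jk}(\omega)\chi_\omega((j-k)t)|}{j!\,k!},\qquad
\phi_{jk}=e^{-|\hat\sigma|^2/s^2}\,\frac{\hat\sigma^j\,\overline{\hat\sigma}^{\,k}}{s^{j+k}}.
\]
For $j\ne k$ we have $|\phi_{jk}|\le|\hat\sigma|/s$, so $\E_\omega|\phi_{jk}|^2\le1/s$. The map $t\mapsto(j-k)t$ is at most $|j-k|$-to-one. Parseval's identity now gives
\[
\|b\|_2\le s^{-1/2}\sum_{j\ne k}\frac{|j-k|^{1/2}}{j!\,k!}=O(s^{-1/2}).
\]
Hence the deterministic set $B_0=T\cup\{t:b(t)>\eta/s\}$ has $O(s)$ elements, and $\sum_{t\in B_0}|y_0(t)-\sigma(t)|^2$ has mean $O(s/\lambda)$.

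For $t\notin B_0$ we have $\E[e^{2\lambda\Re(\zeta y_0(t))}\one_{\mathcal E}]\le e^{(1+2\eta)\lambda}$. Summing over a finite net of values of $\zeta$ gives $\E[e^{2\lambda(1-\eta)|y_0(t)|}\one_{\mathcal E}]\le Ce^{(1+2\eta)\lambda}$. For $r\ge1-\eta$ we have $r^2\le Ce^{2\lambda(1-\eta)(r-1+\eta)}$. It follows that
\[
\E\Bigl[\one_{\mathcal E}\sum_{t\notin B_0}|y_0(t)|^2\one_{\{|y_0(t)|>1-\eta\}}\Bigr]\le CNe^{-(1-6\eta)\lambda}\le Cs(s/N)^\eta=o(s).
\]
Let $B=B_0\cup\{t:|y_0(t)|>1-\eta\}$ and $w=(\sigma-y_0)\one_B$. Then $\|w\|_2^2=o_P(s)$ and $|B|=O_P(s)$. By Cauchy--Schwarz, $\|w\|_1=o_P(s)$.
\end{proof}

It remains to realize $w$ with few additional samples. The golfing scheme of Gross~\cite{Gross11,CP11} does this with independent batches, but on its own it would cost a further $s\log s$ samples. We speed it up by reusing the original sample through ridge regression. For $\kappa\in(0,1]$ and $r\in\C^T$, put
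\[
H=G+\kappa I,\qquad Lr=\frac1m\sum_\nu\xi_\nu(a_\nu^*H^{-1}r)\chi_\nu.
\]
The restriction of $Lr$ to $T$ is $GH^{-1}r$.

\begin{lemma}\label{lem:ridge}
For each fixed $\kappa$ there is a constant $K$ such that, with high probability, $|(La_\omega)(t)|\le K$ for all $\omega$ and all $t\notin T$.
\end{lemma}

\begin{proof}
Fix $t\notin T$. The complex conjugate of $(La_\omega)(t)$ is
\[
Z(\omega)=a_\omega^*v,\qquad v=H^{-1}\frac1m\sum_\nu\xi_\nu\overline{\chi_\nu(t)}\,a_\nu.
\]
Translating both the sample and $\omega$ by $\nu$ multiplies $Z$ by $\overline{\chi_\nu(t)}$. So $\E Z(\omega)=\overline{\chi_\omega(t)}\,\E Z(0)$. But $\E Z(\omega)$ is also a linear combination of the functions $\overline{\chi_\omega(t')}$ with $t'\in T$. By orthogonality, $\E Z(\omega)=0$.

Let $g(\nu)=\overline{\chi_\nu(t)}-Z(\nu)$. Fix $\nu$, and write superscripts $+$ and $-$ for the values obtained when $\xi_\nu$ is set to $1$ and $0$. The definition of $v$ gives
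\[
v^+-v^-=\tfrac1m(H^+)^{-1}a_\nu\,g^-(\nu)=\tfrac1m(H^-)^{-1}a_\nu\,g^+(\nu).
\]
Thus $g^-(\nu)=(1+a_\nu^*(H^-)^{-1}a_\nu/m)\,g^+(\nu)$. Once $\kappa\lambda\ge1$, we get $|g^+(\nu)|\le|g^-(\nu)|\le2|g^+(\nu)|$. So flipping $\xi_\nu$ changes $Z(\omega)$ by at most $2|a_\omega^*H^{-1}a_\nu||g(\nu)|/m$.

Let $Z^{(\nu)}$ be the result of resampling $\xi_\nu$, which flips it with probability at most $\xi_\nu+m/N$. Then
\[
V(\omega):=\sum_\nu\E\bigl[|Z(\omega)-Z^{(\nu)}(\omega)|^2\,\big|\,\xi\bigr]\le4\sum_\nu J(\omega,\nu)|g(\nu)|^2,\qquad
J(\omega,\nu)=\frac{\xi_\nu+m/N}{m^2}\,|a_\omega^*H^{-1}a_\nu|^2.
\]
With $\Delta=1/(\kappa^2\lambda)$, we have
\[
\sum_\nu J(\omega,\nu)=\frac{a_\omega^*H^{-1}(G+I)H^{-1}a_\omega}{m}\le2\Delta,\qquad \E_\omega J(\omega,\nu)\le\Delta\,\frac{\xi_\nu+m/N}{m}.
\]
Let $p\ge2$. Since $|g^+(\nu)|\le|g(\nu)|$, we have $\E[\xi_\nu|g(\nu)|^p]\le(m/N)\E|g(\nu)|^p$. Jensen's inequality then yields
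\[
\E\E_\omega V(\omega)^{p/2}\le4^{p/2}(2\Delta)^{p/2-1}\Delta\sum_\nu\E\Bigl[\frac{\xi_\nu+m/N}{m}|g(\nu)|^p\Bigr]\le(8\Delta)^{p/2}\,\E\E_\nu|g(\nu)|^p.
\]
The moment form of the Efron--Stein inequality~\cite[Theorem 2]{BBLM05} states that a function of independent variables satisfies $\|Z-\E Z\|_{L^p}\le C\sqrt p\,\|V^{1/2}\|_{L^p}$, with $C$ absolute. Taking norms over both the sample and a uniform $\omega$, we obtain
\[
\|Z\|_{L^p}\le C\sqrt{8p\Delta}\,(1+\|Z\|_{L^p}).
\]
For $p=\kappa^2\lambda/(32C^2)$ this gives $\|Z\|_{L^p}\le1$. The probability that $|Z(\omega)|>K$ for some $\omega$ and $t$ is therefore at most $N^2K^{-p}$. Since $p$ is of order $\log N$, this tends to zero for a large constant $K$.
\end{proof}

We now correct the error. Put $k=\lfloor\delta\lambda/2\rfloor$ and $\ell_i=1+2^{-i}\delta\lambda/2$ for $1\le i\le k$. Then $\sum_i\ell_i\le\delta\lambda$ and $\log N/\ell_i=O(2^i)$. Choose a constant $\gamma\le1/4$ with $\gamma^k\le1/N$ for large $N$, and take $\kappa=\gamma\theta$. Condition on an original sample that has at most $2m$ elements, has $G\succeq\theta I$, and satisfies the bound in Lemma~\ref{lem:ridge}.

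Draw independent Bernoulli samples $\xi^{(i)}$ with parameters $m_i=\ell_is$. Starting from $w_1=w$, define
\[
z_i=\sum_\omega\frac{\xi^{(i)}_\omega-m_i/N}{m_i}\,\hat w_i(\omega)\chi_\omega,\qquad
y_i=w_i+z_i-L(z_i|_T),\qquad w_{i+1}=-\kappa H^{-1}(z_i|_T),
\]
where $w_{i+1}$ is extended by zero outside $T$. The vector $w_i+z_i$ is a combination of the characters in the $i$th batch, so $y_i$ lies in the span of the sampled characters. On $T$ we have $y_i=w_i-w_{i+1}$.

Given the past, $\E\|z_i|_T\|_2^2\le\|w_i\|_2^2/\ell_i\le\|w_i\|_2^2$. Since $\|\kappa H^{-1}\|\le\gamma$, it follows that $\E\rho(w_i)\le\gamma^{i-1}\rho(w)$. For $t\notin T$,
\[
y_i(t)-w_i(t)=\sum_\omega\frac{\xi^{(i)}_\omega-m_i/N}{m_i}\,\hat w_i(\omega)\bigl(\chi_\omega(t)-(La_\omega)(t)\bigr).
\]
Given the past, these terms are independent and centered. They are bounded by $(1+K)\rho(w_i)/\ell_i$, and their total variance is at most $(1+K)^2\rho(w_i)^2/\ell_i$. Bernstein's inequality and a union bound give
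\[
\sum_{i=1}^k\E\max_{t\notin T}|y_i(t)-w_i(t)|\le C\sum_{i=1}^k\Bigl(\sqrt{\frac{\log N}{\ell_i}}+\frac{\log N}{\ell_i}\Bigr)\gamma^{i-1}\rho(w)=O(\rho(w)).
\]
Finally, let $y_{k+1}=m^{-1}\sum_\nu\xi_\nu(a_\nu^*G^{-1}w_{k+1})\chi_\nu$. This vector equals $w_{k+1}$ on $T$. By Cauchy--Schwarz, $\|y_{k+1}\|_\infty\le\sqrt{2/\theta}\,\|w_{k+1}\|_2$, which has mean $O(\sqrt s\,\rho(w)/N)$.

The sum $y=y_0+\dots+y_{k+1}$ thus equals $\sigma$ on $T$, and outside $T$ it has modulus at most $1-\eta+o_P(1)$. The union of all the samples is a Bernoulli sample with parameter at most $(1+\delta)m$. By Lemma~\ref{lem:cert}, we have shown the following.

\begin{proposition}\label{prop:recover}
Under \eqref{eq:assume}, and for each fixed $\delta>0$, the vector $x_0$ is recovered with high probability from a Bernoulli sample with parameter $(1+\delta)m$.
\end{proposition}

\subsection{The Least Eigenvalue}\label{sec:least}

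The matrix Chernoff inequality~\cite[Theorem 1.1]{Tropp12} gives, for $\Lambda\ge1$,
\begin{equation}\label{eq:chernoff}
\P[\lambda_{\min}(G)\le1/10]\le se^{-2\lambda/3},\qquad\P[\|G\|\ge\Lambda]\le s(e/\Lambda)^{\Lambda\lambda}.
\end{equation}
No choice of constants in that inequality reaches below $s\log s$ samples. The small-ball method of~\cite{KM15} is also far from sharp here, because the relevant probabilities are of order $1/s$. The next theorem says that it is enough to test one direction at a time and to pay a single factor $s$ for the union over directions. It uses no Fourier structure.

\begin{theorem}\label{thm:small}
Fix $\eps\in(0,1]$ and $c,\tau>0$. There is $\theta>0$ with the following property. Let $a_\omega\in\C^s$ be $N$ vectors with $\|a_\omega\|_2^2=s$ and $\E_\omega a_\omega a_\omega^*=I$. Suppose that $s\to\infty$, that $cs\log s\le m\le N$, and that
\begin{equation}\label{eq:small}
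m\,\E_\omega\bigl[1-\exp(-\tau|a_\omega^*f|^2/s)\bigr]\ge(1+\eps)\log s\quad\text{for every unit vector }f.
\end{equation}
Then $G\succeq\theta I$ with high probability.
\end{theorem}

The coupon collector problem shows that the constant $1$ in front of $\log s$ is optimal. By \eqref{eq:chernoff}, we may assume in the proof that $c\log s\le\lambda\le2\log s$.

We first show that a fixed vector rarely has much weight at the bottom of the spectrum. If it does, a bad direction can be computed from a small part of the sample and then tested against the rest. This is a sample compression argument in the spirit of~\cite{LW86}.

\begin{lemma}\label{lem:compress}
There is $\theta_0=\theta_0(\eps,\tau)\in(0,1/4]$ such that the spectral projection $\Pi$ of $G$ onto $[0,\theta_0]$ has the following property. For each fixed $\eta>0$, all large $s$, and every fixed unit vector $g$,
\[
\P[\|\Pi g\|_2^2\ge\eta]\le s^{-1-\eps/3}.
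\]
\end{lemma}

\begin{proof}
Choose $\delta,\theta_0\in(0,1/4]$ with $(1-\delta)(1+\eps)-8\tau\theta_0\ge1+\eps/2$. By \eqref{eq:chernoff}, there is a constant $\Lambda\ge1$ with $\P[\|G\|>\Lambda]\le s^{-3}$. Let $\mathcal E$ be the event that $\|G\|\le\Lambda$ and $\|\Pi g\|_2^2\ge\eta$.

Put $g_i=(I-G/\Lambda)^ig$. On $\mathcal E$ we have
\[
\|g_k\|_2^2\ge\eta(1-\theta_0/\Lambda)^{2k},\qquad g_k^*Gg_k\le2\theta_0\|g_k\|_2^2+\Lambda(1-2\theta_0/\Lambda)^{2k}.
\]
So we can fix a constant $k$ for which $g_k^*Gg_k\le3\theta_0\|g_k\|_2^2$ on $\mathcal E$.

Independently give each sampled index the label $i\in\{1,\dots,k\}$ with probability $\delta/k$ for each $i$, and no label otherwise. Define
\[
G_i=\frac k{\delta m}\sum_{\omega\text{ labeled }i}a_\omega a_\omega^*,\qquad f=(I-G_k/\Lambda)\cdots(I-G_1/\Lambda)g.
\]
Condition on a sample in $\mathcal E$. Then $0\preceq G_i\preceq(k/\delta)G$ and $\E G_i=G$. Moreover,
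\[
\E\|(G_i-G)g_{i-1}\|_2^2\le\frac k{\delta\lambda}\,g_{i-1}^*Gg_{i-1}=O(1/\lambda).
\]
Telescoping the product gives $\E\|f-g_k\|_2=O(\lambda^{-1/2})$. So for large $s$, with conditional probability at least $1/2$,
\begin{equation}\label{eq:witness}
f\ne0\quad\text{and}\quad f^*Gf\le4\theta_0\|f\|_2^2.
\end{equation}

Now condition instead on the labeled indices and their labels. This determines $f$. The $\xi_\omega$ remain independent, and each has mean at least $(1-\delta)m/N$. Apply Markov's inequality to $\exp(-\tau\lambda f^*Gf/\|f\|_2^2)$. By \eqref{eq:small}, the probability of \eqref{eq:witness} is at most
\[
e^{4\tau\theta_0\lambda}s^{-(1-\delta)(1+\eps)}\le s^{-1-\eps/2}.
\]
Hence $\P[\mathcal E]\le2s^{-1-\eps/2}$, and the lemma follows.
\end{proof}

We next show that adding a vector with little weight at the bottom of the spectrum changes that weight only slightly.

\begin{lemma}\label{lem:rankone}
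Let $W\succeq0$, $\|u\|_2=1$, $\beta>0$ and $b\ge8$. Suppose that the spectral measure $\mu$ of $u$ with respect to $W$ satisfies $\mu([0,2b])\le1/(8\beta)$. Then
\[
u^*e^{-\beta(W+uu^*)}u\ge\tfrac12u^*e^{-\beta W}u-2\beta e^{-\beta b}.
\]
\end{lemma}

\begin{proof}
Put $h(r)=u^*e^{-rW}u$ and $h_1(r)=u^*e^{-r(W+uu^*)}u$. Duhamel's formula gives
\[
h_1(r)=h(r)-\int_0^rh(r-r')h_1(r')\,dr'.
\]
In particular $0\le h_1\le h$, and so
\[
h(\beta)-h_1(\beta)\le\int_0^\beta h(\beta-r)h(r)\,dr\le2\iint_{x\le y}e^{-\beta x}\min\Bigl\{\beta,\frac1{y-x}\Bigr\}\,d\mu(y)\,d\mu(x).
\]
For $x\le b$, the integral of the minimum over $y$ is at most $\beta\mu([0,2b])+1/b\le1/4$. This range contributes at most $h(\beta)/2$. The range $x>b$ contributes at most $2\beta e^{-\beta b}$.
\end{proof}

We can now prove Theorem~\ref{thm:small}. Put
\[
u_\omega=a_\omega/\sqrt s,\qquad W=\lambda G=\sum_\omega\xi_\omega u_\omega u_\omega^*,\qquad W_\omega=W+(1-\xi_\omega)u_\omega u_\omega^*.
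\]
Take $\beta=8/(c\theta_0)$, $\eta=1/(8\beta)$ and $b=\theta_0\lambda/2$. For large $s$ and every $\omega$,
\[
u_\omega^*e^{-\beta W_\omega}u_\omega\ge\tfrac12u_\omega^*e^{-\beta W}u_\omega-2\beta e^{-\beta b}-\one_{\{\|\Pi u_\omega\|_2^2\ge\eta\}}.
\]
This is trivial if $\xi_\omega=1$ or if the indicator equals one, and otherwise it is Lemma~\ref{lem:rankone}. The matrix $W_\omega$ is independent of $\xi_\omega$ and equals $W$ when $\xi_\omega=1$. So Lemma~\ref{lem:compress} gives
\[
\E\trace(We^{-\beta W})=m\,\E\E_\omega u_\omega^*e^{-\beta W_\omega}u_\omega\ge\frac\lambda2\E\trace e^{-\beta W}-\lambda s\bigl(2\beta e^{-\beta b}+s^{-1-\eps/3}\bigr).
\]
On the other hand, $xe^{-\beta x}\le(\lambda/4)(e^{-\beta x}+e^{-\beta\lambda/4})$ for all $x\ge0$ once $\beta\lambda\ge4$. Combining the two bounds,
\[
\E\trace e^{-\beta W}\le se^{-\beta\lambda/4}+8\beta se^{-\beta b}+4s^{-\eps/3}\le5s^{-\eps/3}.
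\]
For $\theta=\eps/(12\beta)$, Markov's inequality gives $\P[\lambda_{\min}(G)\le\theta]\le5e^{\beta\theta\lambda}s^{-\eps/3}\le5s^{-\eps/6}$. This proves the theorem.

\section{A Stable Uncertainty Principle}\label{sec:unc}

In the Fourier case, \eqref{eq:small} can fail for large $\tau$ only if a vector supported on $T$ has almost all of its Fourier energy on a small set. The theorems of~\cite{Tao05,Mes06,DVB08} concern exact supports and do not rule this out. We now bridge that gap.

Let $P_T$ be the orthogonal projection onto the vectors supported on $T$. Let $Q_S$ be the orthogonal projection onto the vectors whose Fourier transform is supported on $S$. Then $Q_S$ is convolution with $k=N^{-1}\sum_{\omega\in S}\chi_\omega$, and
\begin{equation}\label{eq:hs}
\|k\|_\infty=\|k\|_2^2=|S|/N,\qquad\|P_TQ_S\|_F^2=|T||S|/N.
\end{equation}

\begin{theorem}\label{thm:unc}
Suppose that $|T|=O(s)$, $|S|=O(N/s)$ and $\|P_TQ_S\|\to1$. Then along a subsequence there are sets $T'$ and $S'$ such that
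\begin{enumerate}
\item $|T'\setminus T|=o(s)$ and $|S'\setminus S|=o(N/s)$;
\item some nonzero vector is supported on $T'$ and has Fourier transform supported on $S'$;
\item $T'$ is a union of cosets of a subgroup $H$ with $\liminf|H|/s>0$.
\end{enumerate}
\end{theorem}

The third step of the proof adapts the translation argument of Amrein and Berthier~\cite{AB77}. We also use the Balog--Szemer\'edi--Gowers theorem~\cite[Section 2.5]{TV06}: if $\sum_h|T\cap(T+h)|^2\ge|T|^3/K$, then some $A\subset T$ has $|A|\ge c_K|T|$ and $|A-A|\le C_K|T|$.

\medskip
\begin{proof}
All limits in this proof are taken along a fixed nonprincipal ultrafilter on the index set, and ``eventually'' means for a set of indices in the ultrafilter. At the end one extracts an ordinary subsequence. For sequences of sets in time and in frequency, put $\mu(T)=\lim|T|/s$ and $\hat\mu(S)=\lim|S|s/N$. Call a pair $(T,S)$ \emph{tight} if $\lim\|P_TQ_S\|=1$. By \eqref{eq:hs}, a tight pair has $\mu(T)\hat\mu(S)\ge1$.

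\emph{Step 1: a minimal pair.} Among the tight pairs of subsets of $T$ and $S$, the infimum of $\mu+\hat\mu$ is attained. Indeed, take a minimizing sequence of such pairs, and let the position in that sequence tend to infinity slowly enough with the index. Replace $(T,S)$ by a minimizer.

Choose unit vectors $f$ supported on $T$ with $\|f-Q_Sf\|_2\to0$, and write $f_x=f(\cdot-x)$. Then
\begin{equation}\label{eq:nondeg}
E\subset T\text{ and }\mu(E)>0\quad\Longrightarrow\quad\lim\|P_Ef\|_2>0,
\end{equation}
since otherwise $(T\setminus E,S)$ would be a smaller tight pair. The function
\[
\Delta(x)=|T\setminus(T+x)|/s=|(T+x)\setminus T|/s
\]
is even and subadditive.

\emph{Step 2: for each $\delta>0$, there is $c_\delta>0$ such that eventually $|\{x:\Delta(x)\le\delta\}|\ge c_\delta s$.} Let $r(h)=|T\cap(T+h)|$. We have
\[
1-o(1)\le\|P_TQ_SP_T\|_F^2=\sum_h|k(h)|^2r(h)\le(|S|/N)^{3/2}\|r\|_2.
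\]
So $\|r\|_2^2$ is at least a constant times $s^3$. Hence there is $A\subset T$ with $\mu(A)>0$ and $|A-A|=O(s)$.

Cover $T$ greedily by translates of $A$, each time choosing the translate that covers the most new points. Let $T_j$ be the part of $T$ covered after $j$ steps. The gains are nonincreasing, so every translate of $A$ contains at most $|T|/j$ points of $T\setminus T_j$. Put $\alpha=\sup_j\mu(T_j)>0$. Let $T_*=T_{j_*}$, where $j_*\to\infty$ slowly enough that $\mu(T_*)=\alpha$. For fixed $j$,
\[
\|P_{T\setminus T_*}Q_SP_{T_j}\|_F^2=\sum_h|k(h)|^2\,|(T_j+h)\cap(T\setminus T_*)|\le\frac{|S|}N\cdot\frac{j|T|}{j_*}\to0.
\]
Also $\lim\|Q_SP_{T_*\setminus T_j}\|_F^2=(\alpha-\mu(T_j))\hat\mu(S)$, which is small for large $j$. So $P_TQ_SP_T$ is block diagonal with respect to $T_*$ and $T\setminus T_*$, up to an operator of norm $o(1)$. One of $(T_*,S)$ and $(T\setminus T_*,S)$ is therefore tight. By minimality it is the first, and $\alpha=\mu(T)$.

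Fix $\gamma>0$. By \eqref{eq:hs}, we can now choose $j$ with $\lim\|P_{T\setminus T_j}f\|_2<\gamma$. The set $B=T_j-A$ has $O(s)$ elements. Eventually every $f_x$ with $x\in-A$ lies within $2\gamma$ of $P_BQ_Sf_x$. The operator $P_BQ_S$ has bounded Frobenius norm, so only boundedly many of its singular values exceed $\gamma$. Its image of the unit ball is therefore covered by boundedly many balls of radius $2\gamma$. By the pigeonhole principle, a fixed fraction of the $f_x$, $x\in-A$, lie in one ball of radius $4\gamma$. Taking differences, we find at least a constant times $s$ elements $x$ with
\[
\|P_{T\setminus(T+x)}f\|_2\le\|f_x-f\|_2\le8\gamma.
\]
Apply \eqref{eq:nondeg} to the set $E\subset T$ of size at least $\delta s$ on which $f$ has least norm. It shows that, for $\gamma$ small enough, these elements satisfy $\Delta(x)\le\delta$.

\emph{Step 3: there is $\delta>0$ such that no sequence $x$ has $0<\lim\Delta(x)\le\delta$.} Suppose not. For any $\ell$, choose sequences $x_1,\dots,x_\ell$ whose limits $\delta_i=\lim\Delta(x_i)$ satisfy $\delta_1\le1/2$ and $0<\delta_{i+1}\le\delta_i/3$. The set
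\[
E_i=(T+x_i)\setminus\Bigl(T\cup\bigcup_{j>i}(T+x_j)\Bigr)
\]
has $\mu(E_i)\ge\delta_i-\sum_{j>i}\delta_j>0$. On $E_i$ the vectors $f_{x_j}$ with $j>i$ vanish, while $f_{x_i}$ has norm bounded below by \eqref{eq:nondeg}. So Gram--Schmidt turns $f_{x_\ell},\dots,f_{x_1}$ into $\ell$ orthonormal vectors $v_i$ using bounded coefficients. Since $Q_S$ commutes with translations, $\|Q_Sv_i\|_2\to1$. The $v_i$ are supported on $U=\bigcup_i(T+x_i)$, and $\mu(U)\le\mu(T)+1$. Hence
\[
\ell\le\lim\|Q_SP_U\|_F^2\le(\mu(T)+1)\hat\mu(S),
\]
which is false for large $\ell$.

\emph{Step 4: subgroups.} Take $\delta$ from Step 3 and put $H=\{x:\Delta(x)\le\delta\}$. By Step 3, $\max_{x\in H}\Delta(x)\to0$. Subadditivity then shows that $H$ is eventually a subgroup, and Step 2 gives $|H|\ge c_\delta s$. Summing over the cosets $C$ of $H$,
\[
\sum_C\min\{|C\cap T|,|C\setminus T|\}\le2\sum_C\frac{|C\cap T||C\setminus T|}{|H|}=\frac{2s}{|H|}\sum_{x\in H}\Delta(x)=o(s).
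\]
So $T$ differs in $o(s)$ points from a union $T'$ of cosets of $H$.

The hypotheses and the minimality are symmetric under the Fourier transform, with $s$ replaced by $N/s$. So $S$ differs in $o(N/s)$ points from a union $S'$ of cosets of a subgroup $K$ with $\hat\mu(K)>0$. By \eqref{eq:hs}, the pair $(T',S')$ is tight.

\emph{Step 5: exactness.} Let $K^\perp$ be the annihilator of $K$, which has $O(s)$ elements, and put $H_0=H\cap K^\perp$. The kernel of $Q_{S'}$ is supported on $K^\perp$, so $Q_{S'}$ commutes with $P_C$ for each coset $C$ of $K^\perp$. Hence $\max_C\|P_{T'\cap C}Q_{S'}\|\to1$. The set $T'$ consists of boundedly many cosets of $H$, so $|T'\cap C|=O(|H_0|)$. By \eqref{eq:hs} we get $\mu(H_0)>0$. Thus $q=|K^\perp|/|H_0|$ is bounded.

Let $C$ and $C'$ range over the cosets of $K^\perp$ and $H_0^\perp$, respectively. The projections $P_C$ and $Q_{C'}$ commute with each other, with $P_{T'}$, and with $Q_{S'}$. So $\C^N$ is the orthogonal sum of the ranges of $P_CQ_{C'}$, and each range is invariant under $P_{T'}$ and $Q_{S'}$. A translation and a modulation identify each range with the functions on $K^\perp/H_0\cong\Z_q$. There $P_{T'}$ and $Q_{S'}$ act as a time projection and a frequency projection of $\Z_q$.

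It follows that $\|P_{T'}Q_{S'}\|$ is the norm of a submatrix of the unitary $q\times q$ Fourier matrix. Such norms take finitely many values for bounded $q$. The limit is one, so eventually the norm equals one, and the ranges of $P_{T'}$ and $Q_{S'}$ share a nonzero vector.
\end{proof}

\section{Bounds}\label{sec:bounds}

We now prove Theorems~\ref{thm:main} and~\ref{thm:free}, beginning with their first parts.

\subsection{Recovery Above the Threshold}

Put $M'=M(N,(1+\eps)s)$ in the setting of Theorem~\ref{thm:main}, and $M'=s\log(N/s)$ in the setting of Theorem~\ref{thm:free}. In both cases $s\log(N/s)\le M'=O(s\log N)$ for large $s$. Suppose that, along some sequence, the probability of recovery from at least $(1+\eps)M'$ samples stays bounded away from one. Enlarge the support of $x_0$ to a set $T$ with $s$ elements, and let $m=(1+\eps/2)M'$. Then $m\ge cs\log s$.

We claim that, for some fixed $\tau$ and along a subsequence, \eqref{eq:small} holds with $\eps/4$ in place of $\eps$. Otherwise there are numbers $\tau\to\infty$ and unit vectors $f$ supported on $T$ such that
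\[
\E_\omega\bigl[1-\exp(-\tau|\hat f(\omega)|^2/s)\bigr]<\frac\kappa s,\qquad\text{where }\kappa=\frac{(1+\eps/4)\,s\log s}m=O(1).
\]
Let $S=\{\omega:|\hat f(\omega)|^2/s\ge\tau^{-1/2}\}$. Then $|S|\le(1+o(1))\kappa N/s$. For $0\le x\le\tau^{-1/2}$, concavity gives $1-e^{-\tau x}\ge(1-e^{-\sqrt\tau})\sqrt\tau\,x$. Therefore
\[
\|f-Q_Sf\|_2^2=\E_\omega|\hat f(\omega)|^2\one_{\{\omega\notin S\}}=O(\kappa/\sqrt\tau)\to0.
\]
So $\|P_TQ_S\|\to1$, and \eqref{eq:hs} shows that $\kappa\ge1-o(1)$. Let $T'$ and $S'$ be the sets provided by Theorem~\ref{thm:unc}.

In the setting of Theorem~\ref{thm:free}, any coset of $H$ in $T'$ contradicts the assumption that the supports are comb-free. In the setting of Theorem~\ref{thm:main}, we have $|T'|\le(1+\eps)s$ and $|S'|\le(1+o(1))\kappa N/s$. So $D'=D(N,(1+\eps)s)$ is at least $(1-o(1))s/\kappa$. As $\kappa$ is bounded, this gives
\[
M'\ge D'\log D'\ge(1-o(1))\frac{s\log s}\kappa=(1-o(1))\frac{1+\eps/2}{1+\eps/4}M',
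\]
which is again a contradiction. The claim follows.

Along the subsequence, Theorem~\ref{thm:small} now gives $G\succeq\theta I$ with high probability. So \eqref{eq:assume} holds with $\eps/2$ in place of $\eps$. Proposition~\ref{prop:recover} with $\delta=\eps/4$ gives recovery with high probability from a Bernoulli sample with parameter $(1+7\eps/8)M'$. This contradicts the choice of the sequence, and proves the first parts of both theorems.

\subsection{Failure Below the Gaussian Threshold}\label{sec:riesz}

We prove the second part of Theorem~\ref{thm:free}. It suffices to find a vector $z$ with $\hat z=\hat\sigma$ on $\Omega$ and $\|z\|_1<s$. Indeed, for small $r>0$ the feasible vector $x_0-r\sigma+rz$ then has norm at most $\|x_0\|_1-rs+r\|z\|_1<\|x_0\|_1$. We build $z$ from a Riesz product, the classical tool for interpolating Fourier coefficients, and use a stopping rule to keep it bounded.

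Let $\omega_1,\dots,\omega_m$ be independent and uniform, with $\lambda=m/s\sim(1-\eps)\log(N/s)$. Choose $\eta\in(0,1)$ with $(1-\eps)(1+\eta)^2(1-\eta)^{-2}<1-\eps/2$. Put
\[
s'=(1-\eta)s,\qquad\phi=2\hat\sigma/s',\qquad X_j(t)=\Re\bigl(\phi(\omega_j)\chi_{\omega_j}(t)\bigr),\qquad\Gamma=(N/s)^{1-\eps/2}.
\]
By hypothesis, $\|\phi\|_\infty=o(1)$ and $m\|\phi\|_\infty^2\le N^{o(1)}$. We have
\[
\E X_j(t)=\frac{2\Re\sigma(t)}{s'},\qquad\E X_j(t)^2=\frac{2\bigl(s+\Re(\sigma*\sigma)(2t)\bigr)}{s'^2}.
\]
Since $\|\sigma*\sigma\|_1\le s^2$, the set $B=T\cup\{t:|(\sigma*\sigma)(2t)|>\eta s\}$ has $O(s)$ elements. Define
\[
R_0=\one_{\Z_N\setminus B},\qquad F_j=R_{j-1}\one_{\{R_{j-1}\le\Gamma\}},\qquad R_j=R_{j-1}+F_jX_j.
\]
For each $t$, the sequence $R_j(t)$ is a martingale with values in $[0,2\Gamma]$. It is frozen once it exceeds $\Gamma$.

A second-order expansion of $(1+x)^{1+\eta}$ gives
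\[
\E R_m(t)^{1+\eta}\le\exp\bigl((1+o(1))\,\eta\lambda(1+\eta)^2(1-\eta)^{-2}\bigr).
\]
By the choice of $\eta$, the frozen mass therefore satisfies
\begin{equation}\label{eq:frozen}
\E\E_tR_m(t)\one_{\{R_m(t)>\Gamma\}}\le\Gamma^{-\eta}\,\E\E_tR_m(t)^{1+\eta}\le N^{-c'}.
\end{equation}
Here and below, $c'>0$ is a constant that may change from line to line.

Write $\tilde F=\hat F/N$. If $F$ is $F_i$ or $R_{i-1}$, then $0\le F\le2\Gamma$ and $\E\E_tF\le1$. So Parseval's identity gives
\begin{equation}\label{eq:pars}
\E\E_\omega|\tilde F(\omega)|^2\le2\Gamma/N.
\end{equation}
For any $\nu$,
\[
\tilde R_i(\nu)-\tilde R_{i-1}(\nu)=\tfrac12\phi(\omega_i)\tilde F_i(\nu-\omega_i)+\tfrac12\overline{\phi(\omega_i)}\tilde F_i(\nu+\omega_i).
\]
If $\nu$ is determined by $\omega_1,\dots,\omega_{i-1}$, this is a martingale difference. By \eqref{eq:pars}, its second moment is at most $2\|\phi\|_\infty^2\Gamma/N$.

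First take $\nu=0$. Doob's inequality shows that, with high probability, $\E_tR_j$ is within $N^{-c'}$ of one for all $j$. The frozen mass increases with $j$, so \eqref{eq:frozen} also gives $\max_j|\tilde F_j(0)-1|\le N^{-c'}$ with high probability.

Next take $\nu=\omega_j$. Then
\[
\tilde R_m(\omega_j)-\tfrac12\phi(\omega_j)\tilde F_j(0)=\tilde R_{j-1}(\omega_j)+\tfrac12\overline{\phi(\omega_j)}\tilde F_j(2\omega_j)+\bigl(\tilde R_m(\omega_j)-\tilde R_j(\omega_j)\bigr).
\]
The first two terms on the right have second moment $O(\Gamma/N)$, by \eqref{eq:pars} and because doubling is at most two-to-one. The last term has second moment at most $2m\|\phi\|_\infty^2\Gamma/N$. Now $m\Gamma/N=\lambda(s/N)^{\eps/2}\le N^{-c'}$ and $\sum_j|\phi(\omega_j)|^2\le N^{o(1)}$. We conclude that
\[
\sum_{j=1}^m\bigl|\tilde R_m(\omega_j)-\tfrac12\phi(\omega_j)\bigr|^2=o_P(1).
\]

The vector $z_0=s'R_m/N$ thus has $\|z_0\|_1=(1+o_P(1))s'$, and the residual $\hat\sigma-\hat z_0$ has $\ell_2(\Omega)$ norm $o_P(s)$. Put $z=z_0+Q_\Omega(\sigma-z_0)$. Then $\hat z=\hat\sigma$ on $\Omega$, and
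\[
\|z-z_0\|_1\le\sqrt N\,\|z-z_0\|_2=\|\hat\sigma-\hat z_0\|_{\ell_2(\Omega)}=o_P(s).
\]
So $\|z\|_1<s$ with high probability, and Theorem~\ref{thm:free} is proved.

The Rudin--Shapiro signs on $T=\{0,\dots,s-1\}$ satisfy $\|\hat\sigma\|_\infty\le5\sqrt s$~\cite{Rudin59}. This gives the second part of Theorem~\ref{thm:main} whenever $M(N,s)=s\log(N/s)$.

\subsection{Failure Below the Coupon Collector Threshold}

Suppose instead that $M(N,s)=D\log D$, where $D=D(N,s)$. Then $D\to\infty$. Let $f$ be an $s$-sparse vector whose Fourier support $S$ has $N/D$ elements. Take a Bernoulli sample with parameter $m=(1-\eps)D\log D$, and put $p=m/N=o(1)$.

Let $X$ be the number of $\nu$ for which $S+\nu$ misses $\Omega$. The overlap $|S\cap(S+\nu)|/|S|$ lies in $[0,1]$ and has average $1/D$. By convexity,
\[
\frac{\E X^2}{(\E X)^2}=\E_\nu(1-p)^{-|S\cap(S+\nu)|}\le1+\frac{(1-p)^{-|S|}}D=1+D^{-\eps+o(1)}.
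\]
So $X>0$ with high probability. In that case one of the modulations $\chi_\nu f$ has a Fourier transform that vanishes on $\Omega$.

Choose $x_0$ with the same support as $f$, and with phases $\sigma$ such that $\sigma^*(\chi_\nu f)\ne0$ for all $\nu$. Almost every choice of phases has this property. When $X>0$, adding a suitable small complex multiple of $\chi_\nu f$ to $x_0$ lowers its $\ell_1$ norm and preserves the data. This completes the proof of Theorem~\ref{thm:main}.

\section{Discussion}

The factor $1+\eps$ in the argument of $M$ cannot be removed. Let $N=2^k$ and $s=2^j-1$, and let $T$ be the subgroup of order $2^j$ with one point deleted. With $(1-\eps)s\log s$ samples, at least two residue classes modulo $2^j$ are missed with high probability. A combination of the two corresponding combs vanishes at the deleted point, so recovery fails for generic phases on $T$. Yet $D(N,s)$ is only $2^{j-1}$.

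The recovery bound extends to multidimensional transforms. Theorem~\ref{thm:small} uses no group structure, and the proof of Theorem~\ref{thm:unc} works in any finite abelian group. Cyclicity enters Section~\ref{sec:construct} only through the multiplicity of the map $t\mapsto(j-k)t$. In $\Z_n^d$ this multiplicity is at most $|j-k|^d$, and the series in Lemma~\ref{lem:rough} still converges. So the first part of Theorem~\ref{thm:main} holds in $\Z_n^d$ for fixed $d$, with $N=n^d$ and with $D$ defined in that group.

Two limitations remain. The proof of Theorem~\ref{thm:unc} uses compactness, so it gives no explicit value of $s_0$ and no rate for the failure probability. Also, Lemma~\ref{lem:ridge} and Theorem~\ref{thm:small} need $m/s$ to be of logarithmic size, which is why we assume $s\le N^{1-c}$. Our methods do not decide whether the prime-length threshold remains $s\log(N/s)$ for all signals when $N/s$ grows very slowly.

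\end{document}
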